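\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\eps}{\varepsilon}
\newcommand{\real}{\mathbb{R}}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\disp}{disp}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\im}{im}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]

\begin{document}

\title{Implicit Smoothing of Group Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a closed connected Riemannian manifold of dimension $m\ge 2$. We prove that group actions on $M$ with small metric distortion become smooth after a continuous change of coordinates. First, there is a constant $K_m>1$ such that every action of a compact group by $K_m$-quasiconformal homeomorphisms is topologically conjugate to a smooth action on $M$. The best earlier result known to us covers finite cyclic groups of nearly isometric maps in dimension three. Second, if the generators of a group with Kazhdan's property~(T) act by $(1+\eps)$-bi-Lipschitz homeomorphisms, then the action preserves some smooth structure and some smooth Riemannian metric. Here $\eps$ depends only on the group, its generators and $m$. Third, isometric actions of both kinds of groups are topologically rigid under small Lipschitz perturbations, and hence under small $C^1$ perturbations. The smooth model is the zero set of an implicit function in a Hilbert space, obtained by averaging tangent projections over a point sample and over the group.
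\end{abstract}

\section{Introduction}

A compact group of homeomorphisms can behave very differently from a compact group of diffeomorphisms. Bing~\cite{bing} found an involution of $S^3$ whose fixed set is a wild sphere, and no change of coordinates makes it smooth. In contrast, Palais~\cite{palais70} showed that every $C^1$ action of a compact Lie group on a closed manifold is conjugate to a smooth one. This raises the problem of finding a purely metric condition that makes an action smoothable.

Several partial answers are known. A compact group acting faithfully by Lipschitz or quasiconformal maps is a Lie group~\cite{RS,martin}, but this does not make the action smooth. Pardon~\cite{pardon} showed that finite group actions on 3-manifolds are uniform limits of smooth actions. Freedman and Starbird~\cite{FS} showed that no conjugate of Bing's involution is Lipschitz. The closest result is due to Grillet~\cite{grillet}: an action of a finite cyclic group on a closed 3-manifold by $(1+\frac{1}{4000})$-bi-Lipschitz homeomorphisms is conjugate to a smooth action. It leaves open whether small distortion suffices for other groups and in other dimensions.

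In higher dimensions the distortion has to be small. There is a smooth involution of $S^5$ whose fixed set is a lens space with fundamental group $\mathbb{Z}/3$~\cite{bredon}. Its suspension is a bi-Lipschitz involution of $S^6$ whose fixed set is not a manifold.

A similar regularity threshold appears in rigidity theory. Nearby $C^1$ actions of a compact Lie group are conjugate~\cite{palais61}. Fisher and Margulis~\cite{FM} proved that an isometric action of a group with property~(T) is conjugate to all its $C^k$-small perturbations when $k>1$. We know of no such theorem for $C^1$ or Lipschitz perturbations.

In this paper, we settle the smoothing problem for small distortion in every dimension. Let $M$ be a closed connected Riemannian manifold of dimension $m\ge2$. First, there exists $K_m>1$ such that every continuous action of a compact group on $M$ by $K_m$-quasiconformal homeomorphisms is conjugate to a smooth action on $M$ (Theorem~\ref{thm:compact}). This includes all bi-Lipschitz actions with constant close enough to~1, and $K_m$ depends on neither $M$ nor the group. Second, for a group with property~(T), it is enough that finitely many generators are nearly isometric (Theorem~\ref{thm:kazhdan}). Third, isometric actions are rigid under perturbations that are only Lipschitz (Theorem~\ref{thm:rigid}). As a consequence, every compact group of $(1+\eps)$-bi-Lipschitz homeomorphisms of the round sphere $S^m$ is conjugate into $\mathrm{O}(m+1)$ when $\eps$ is small in terms of $m$ (Theorem~\ref{thm:isom}).

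Our main tool comes from the implicit manifold reconstruction of Cheng and Chiu~\cite{CC}. They take a weighted average of the tangent projections at nearby sample points and extract a normal space $L_x$ from its spectrum. They then reconstruct the manifold as the set of points $x$ for which $x-a_x$ is orthogonal to $L_x$, where $a_x$ is a weighted average of the samples. This needs no normal frame, no parametrization and no initial surface. The data enter only through averages, so they can also be averaged over a group. The zero set is then exactly invariant, although the sample is not. We apply this at every scale to an equivariant copy of $M$ in $L^2(G,\real^n)$. That copy need not be smooth or lie in a finite-dimensional space, so we prove the required estimates from the beginning.

Some other ideas are borrowed. Weinstein~\cite{weinstein} averaged projections over a group in the same way, to make an almost invariant smooth submanifold invariant. Passing from each scale to the next is Reifenberg's method~\cite{reifenberg,DT}, and reconstruction in Hilbert spaces appears in~\cite{FIKLN}. Our use of averaging operators for property~(T) follows~\cite{FM}, and a related argument gives compactness of certain $C^1$ actions in~\cite{BDZ}.

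We define the function in the next section. Sections~\ref{sec:prelim}--\ref{sec:recon} analyze its zero set, and Sections~\ref{sec:compact}--\ref{sec:rigid} treat group actions.

\section{Function formulation}
\label{sec:def}

Let $H$ be a real Hilbert space. Let a compact group $G$ act on $H$ by linear isometries, with $g\mapsto gx$ continuous for every $x$. Integrals over $G$ use the Haar probability measure. Let $X\subset H$ be compact and $G$-invariant.

An affine $m$-plane $V$ through a point $o\in X$ \emph{$\delta$-fits} $X$ in the ball $B(o,R)$ if every point of $X\cap B(o,R)$ is within $\delta R$ of $V$, and every point of $V\cap B(o,R)$ is within $\delta R$ of $X$. The set $X$ is \emph{$(\delta,R_0)$-flat} if such a plane exists for all $o\in X$ and $0<R\le R_0$. We assume this up to the end of Section~\ref{sec:recon}, with $\delta$ smaller than a constant that depends only on $m$.

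Fix a scale $r\le R_0/1000$. For each $o\in X$, choose a plane $V(o,r)$ that $\delta$-fits $X$ in $B(o,1000r)$. Let $P$ be a maximal $r$-separated subset of $X$. For $p\in P$, let $T_p$ be the orthogonal projection onto the direction of $V(p,r)$. None of these choices has to respect $G$.

Fix a smooth function $\chi:\real\to[0,1]$ that equals 1 on $(-\infty,4]$ and 0 on $[9,\infty)$. On the set $U=\{x:\dist(x,X)<r\}$, define the weights
\[
\omega(x,p)=\frac{\chi(|x-p|^2/r^2)}{\sum_{q\in P}\chi(|x-q|^2/r^2)}.
\]
The denominator is at least 1. For $x\in U$, define
\[
C_x=\int_G\sum_{p\in P}\omega(g^{-1}x,p)\,gT_pg^{-1}\,dg,
\qquad
a_x=\int_G\sum_{p\in P}\omega(g^{-1}x,p)\,gp\,dg .
\]
The integrands are norm-continuous in $g$ because $T_p$ has finite rank. Their derivatives in $x$ of each order are bounded uniformly in $g$, so $C_x$ and $a_x$ are smooth in $x$.

We will see that $C_x$ has $m$ eigenvalues near 1 and that the rest of its spectrum is near 0. Let $L_x$ be the orthogonal complement of the corresponding $m$ eigenvectors, and let $N_x$ be the orthogonal projection onto $L_x$. Our function and its zero set are
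\[
\varphi(x)=N_x(x-a_x),\qquad Z_r=\{x\in U:\varphi(x)=0\}.
\]
Invariance of the Haar measure gives $C_{gx}=gC_xg^{-1}$ and $a_{gx}=ga_x$. Hence $L_{gx}=gL_x$, and $Z_r$ is $G$-invariant.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Definitions}

Constants in $O(\cdot)$ depend only on $m$. For an affine plane $V$, we write $T_V$ for the orthogonal projection onto its direction, $N_V=I-T_V$, $V^\perp=\im N_V$, and $\pi_V$ for the nearest point map onto $V$. A linear \emph{similarity} is a positive multiple of a linear isometric embedding.

The Riemannian distance on $M$ is $d$. By Nash's theorem, we may regard $M$ as isometrically embedded in some $\real^n$. Constants in $O_M(\cdot)$ may depend on $M$ and on this embedding. A homeomorphism $f$ is \emph{$K$-quasiconformal} if it is locally in $W^{1,m}$ and $\norm{Df}^m\le K|\det Df|$ almost everywhere. An $L$-bi-Lipschitz homeomorphism is $L^{2m-2}$-quasiconformal.

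We call an action on a closed smooth manifold \emph{smooth} if it is given by a continuous homomorphism into the isometry group of some smooth Riemannian metric. By the Myers--Steenrod theorem, that isometry group is a compact Lie group acting smoothly.

Finite generating sets are always symmetric and contain the identity. If $\Gamma$ is generated by $S$ and acts on a Hilbert space, put $\disp(v)=\max_{s\in S}|sv-v|$. The group has \emph{property~(T)} if there exists $\kappa>0$ such that $\disp(v)\ge\kappa|v|$ for all $v$, in every orthogonal representation without nonzero invariant vectors.

\subsection{Basic results}

We record two elementary facts and three results from the literature.

\begin{lemma}
\label{lem:planes}
\begin{enumerate}
\item[(i)] Suppose that $V$ and $V'$ $\delta$-fit $X$ in $B(o,R)$ and $B(o',R')$, where $R/2\le R'\le R$ and $|o-o'|\le R/4$. Then $\norm{T_V-T_{V'}}=O(\delta)$.
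\item[(ii)] For $o\in X$, an $r$-separated subset of $X$ has $O(1)$ points in $B(o,200r)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider (i). For a unit vector $e$ parallel to $V'$, the points $o'$ and $o'+Re/4$ are within $\delta R$ of $X\cap B(o,R)$, and so within $2\delta R$ of $V$. Thus $\norm{N_VT_{V'}}=O(\delta)$. This norm equals $\norm{T_V-T_{V'}}$ because the planes have the same finite dimension.

Consider (ii). The points project to an $(r/2)$-separated subset of an $m$-ball of radius $200r$ in $V(o,r)$.
\end{proof}

\begin{lemma}
\label{lem:riesz}
Let $T$ be an orthogonal projection of rank $m$. For self-adjoint $C$ with $\norm{C-T}<1/4$, let $\Sigma(C)$ be the spectral projection of $C$ for $[3/4,5/4]$. Then $\Sigma(C)$ has rank $m$, and $\Sigma$ is smooth with derivative $O(1)$.
\end{lemma}
\begin{proof}
We have $\Sigma(C)=\frac1{2\pi i}\oint(\zeta-C)^{-1}d\zeta$ over the circle $|\zeta-1|=1/2$, on which the resolvent has norm at most 4. The rank is constant along the segment from $T$ to $C$.
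\end{proof}

The next statement follows from two standard theorems. Normalized $K$-quasiconformal maps form a normal family, and a 1-quasiconformal homeomorphism of $\real^m$ is a similarity.

\begin{lemma}[\cite{vaisala,reshetnyak}]
\label{lem:qc}
For every $\eta>0$ there exist $K'>1$ and $R'>1$, depending only on $m$ and $\eta$, with the following property. If $f:B(0,R')\to\real^m$ is a $K'$-quasiconformal embedding of the $m$-ball and $f(0)=0$, then some linear similarity $A$ satisfies $|f(v)-Av|\le\eta\norm{A}$ for $|v|\le1$.
\end{lemma}

\begin{lemma}[Delorme, see \cite{BHV}]
\label{lem:delorme}
Every affine isometric action of a group with property~(T) on a real Hilbert space has a fixed point.
\end{lemma}

\begin{lemma}[\cite{GKR}]
\label{lem:gkr}
Let $J$ be a compact Lie group with a bi-invariant distance. For every $\eta>0$ there exists $\eta'>0$ such that the following holds for every compact Lie group $G$. If $\alpha:G\to J$ is continuous and $\dist(\alpha(gg'),\alpha(g)\alpha(g'))\le\eta'$ for all $g,g'$, then $\alpha$ is uniformly within $\eta$ of a continuous homomorphism.
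\end{lemma}

\section{Accuracy of $L_x$ and $Z_r$}

Throughout this section, $o$ is any point of $X$ and $V=V(o,r)$. We first show that $\varphi$ is $C^1$-close to the linear equation of $V$.

\begin{lemma}
\label{lem:accuracy}
On $U\cap B(o,100r)$, the projection $N_x$ is well defined and smooth, with $\norm{N_x-N_V}=O(\delta)$ and $\norm{DN_x}=O(\delta/r)$. The function $E(x)=\varphi(x)-N_V(x-o)$ satisfies $|E|=O(\delta r)$ and $\norm{DE}=O(\delta)$ there.
\end{lemma}
\begin{proof}
Fix $g$. Only the points $gp$ within $3r$ of $x$ contribute to the integrands or their derivatives. By Lemma~\ref{lem:planes}(ii), there are $O(1)$ of them. So the weights $\omega(g^{-1}x,p)$ have sum 1, and the norms of their gradients have sum $O(1/r)$.

Since $X$ is invariant, $gV(p,r)$ $\delta$-fits $X$ in $B(gp,1000r)$. Every contributing point therefore satisfies
\[
\norm{gT_pg^{-1}-T_V}=O(\delta),\qquad |N_V(gp-o)|=O(\delta r).
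\]
Summing over $p$ and integrating over $g$ gives $\norm{C_x-T_V}=O(\delta)$ and $\norm{DC_x}=O(\delta/r)$. The claims about $N_x$ follow from Lemma~\ref{lem:riesz}. In the same way, $N_V(a_x-o)$ has size $O(\delta r)$ and derivative $O(\delta)$, while $x-a_x$ has size $O(r)$ and derivative $O(1)$. It remains to observe that
\[
E(x)=(N_x-N_V)(x-a_x)-N_V(a_x-o). \qedhere
\]
\end{proof}

The zero set is therefore locally a graph of small slope.

\begin{lemma}
\label{lem:graph}
There is a smooth map $u:V\cap B(o,90r)\to V^\perp$ with $|u|=O(\delta r)$ and $\norm{Du}=O(\delta)$ whose graph lies in $Z_r$ and contains $Z_r\cap B(o,90r)$. Consequently, $Z_r$ is a compact smooth $m$-dimensional submanifold of $H$ at Hausdorff distance $O(\delta r)$ from $X$.
\end{lemma}
\begin{proof}
The vector $\varphi(x)$ lies in $L_x$, and $N_V$ is injective on $L_x$. So $\varphi(x)=0$ if and only if $N_V\varphi(x)=0$.

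Let $y\in V\cap B(o,90r)$, and let $w\in V^\perp$ with $|w|\le r/2$. Then $y+w\in U\cap B(o,100r)$, and the equation becomes $w=-N_VE(y+w)$. By Lemma~\ref{lem:accuracy}, the right hand side is a contraction in $w$. Its fixed point $u(y)$ is smooth in $y$ and obeys the stated bounds. Any zero $x\in B(o,90r)$ has $|N_V(x-o)|=|E(x)|=O(\delta r)$, so it lies on the graph.

The graphs over the closed discs of radius $3r$ centered at the finitely many points of $P$ cover $Z_r$. This gives compactness and the bound on the Hausdorff distance.
\end{proof}

\section{Equivariant reconstruction}
\label{sec:recon}

We show that $Z_r$ is equivariantly homeomorphic to $X$. The homeomorphism is a limit of projections that move a point $x$ inside $x+L_x$.

\begin{lemma}
\label{lem:proj}
If $\dist(x,X)<r/10$, then $(x+L_x)\cap B(x,r/4)$ contains exactly one point $\rho_r(x)$ of $Z_r$. The map $\rho_r$ is smooth and equivariant. For $o\in X$, $V=V(o,r)$ and such $x\in B(o,20r)$,
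\[
|\rho_r(x)-\pi_V(x)|=O(\delta r),\qquad \norm{D\rho_r(x)-T_V}=O(\delta).
\]
\end{lemma}
\begin{proof}
The map $N_x:V^\perp\to L_x$ is an isomorphism that changes lengths by a factor $1\pm O(\delta)$. For $w\in V^\perp$ with $|w|\le r/2$, Lemma~\ref{lem:graph} shows that $x+N_xw\in Z_r$ if and only if
\[
w=-N_V(x-o)+e(x,w),
\]
where
\[
e(x,w)=(I-N_VN_x)w+u\bigl(\pi_V(x+N_xw)\bigr).
\]
The term $e$ has size $O(\delta r)$ and derivative $O(\delta)$ in both variables, and $|N_V(x-o)|\le r/10+O(\delta r)$. So there is a unique solution $w(x)$. It is smooth, with $w=-N_V(x-o)+O(\delta r)$ and $Dw=-N_V+O(\delta)$. The estimates for $\rho_r(x)=x+N_xw(x)$ follow from Lemma~\ref{lem:accuracy}. Uniqueness implies equivariance.
\end{proof}

The estimates hold in particular on the convex set
\[
W_o=\{x:|T_V(x-o)|<10r,\ |N_V(x-o)|<r/20\}.
\]
We apply $\rho_r$ to submanifolds that resemble $X$ at scale $r$.

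\begin{definition}
A compact smooth $m$-dimensional submanifold $Y\subset H$ is a \emph{$(\theta,r)$-model} of $X$ if its Hausdorff distance from $X$ is at most $\theta r$, and $|N_{V(o,r)}(y-y')|\le\theta|y-y'|$ for all $o\in X$ and $y,y'\in Y\cap B(o,5r)$.
\end{definition}

By Lemmas~\ref{lem:planes}(i) and~\ref{lem:graph}, $Z_r$ is an $(O(\delta),r)$-model, and so is $Z_{2r}$ when it is defined.

\begin{lemma}
\label{lem:step}
Let $Y$ be a $(\theta,r)$-model, where $\theta\ge\delta$ is small enough in terms of $m$. Then $\rho_r:Y\to Z_r$ is a diffeomorphism that moves points by $O(\theta r)$. If $y,y'\in Y$ and $|y-y'|\le3r$, then $|\rho_r(y)-\rho_r(y')|\ge\frac34|y-y'|$.
\end{lemma}
\begin{proof}
Choose $o\in X$ within $\theta r$ of $y$, and let $V=V(o,r)$. Lemma~\ref{lem:proj} gives the bound on the displacement. Both $y$ and $y'$ lie in $W_o$, where $\rho_r-\pi_V$ is $O(\delta)$-Lipschitz. Hence
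\[
|\rho_r(y)-\rho_r(y')|\ge|T_V(y-y')|-O(\delta)|y-y'|\ge\tfrac34|y-y'|.
\]
So $\rho_r|_Y$ is an immersion. Points with the same image are $O(\theta r)$ apart, so it is also injective. Its image is open and closed in $Z_r$. The image meets each of the connected graphs in Lemma~\ref{lem:graph}, so it is all of $Z_r$.
\end{proof}

We can now pass to the limit.

\begin{theorem}
\label{thm:recon}
There exists $\theta_0>0$, depending only on $m$, such that the following holds. Let $X$ be compact, $G$-invariant and $(\delta,R_0)$-flat. Let $Y$ be a $G$-invariant $(\theta,r)$-model of $X$, with $r\le R_0/1000$ and $\delta\le\theta\le\theta_0$. Then there is an equivariant homeomorphism $f:Y\to X$ that moves points by $O(\theta r)$. If $\delta$ is small enough in terms of $m$, this applies to $Y=Z_r$.
\end{theorem}
\begin{proof}
Let $r_j=2^{-j}r$. Put $f_0=\rho_{r_0}|_Y$ and $f_j=\rho_{r_j}\circ f_{j-1}$. By Lemma~\ref{lem:step}, $f_j:Y\to Z_{r_j}$ is an equivariant diffeomorphism, and $|f_j-f_{j-1}|=O(\delta r_j)$. So $f_j$ converges uniformly to an equivariant continuous map $f$ with $|f-f_j|=O(\delta r_j)$. Since $Z_{r_j}\to X$ in the Hausdorff distance, $f(Y)=X$.

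Let $y\ne y'$, and put $t_j=|f_j(y)-f_j(y')|/r_j>0$. If $t_j\le1$, then Lemma~\ref{lem:step} gives $t_{j+1}\ge\frac32t_j$. Thus $t_j>1$ for some $j$, and then $|f(y)-f(y')|\ge r_j-O(\delta r_j)>0$. A continuous bijection between compact metric spaces is a homeomorphism.
\end{proof}

The action of $G$ on $Y$ is smooth, because $G$ preserves the Riemannian metric that $H$ induces on $Y$.

\section{Compact groups}
\label{sec:compact}

Let a compact group $G$ act continuously on $M\subset\real^n$. From now on, $H=L^2(G,\real^n)$ with the action $(\gamma F)(g)=F(g\gamma)$. Define
\[
\Phi:M\to H,\qquad \Phi(x)(g)=gx,\qquad X=\Phi(M).
\]
The map $\Phi$ is continuous, injective and equivariant. We show that it is close to a similarity on every small ball when the dilatation is small.

\begin{lemma}
\label{lem:similar}
For every $\eta\in(0,1/7)$ there exists $K>1$, depending only on $m$ and $\eta$, such that the following holds. If $G$ acts by $K$-quasiconformal homeomorphisms, then there exists $R_0>0$ such that for all $R\le R_0$ and $o=\Phi(x)\in X$, there are $t>0$ and a linear similarity $A:T_xM\to H$ with these properties:
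\begin{enumerate}
\item[(i)] $|\Phi(\exp_xv)-o-Av|\le\eta t\norm{A}$ for $|v|\le t$.
\item[(ii)] $R\le t\norm{A}\le3R$, and $\Phi^{-1}(B(o,R))\subset B(x,t)$.
\item[(iii)] $t\to0$ as $R\to0$, uniformly in $x$.
\end{enumerate}
In particular, the plane $o+\im A$ $3\eta$-fits $X$ in $B(o,R)$.
\end{lemma}
\begin{proof}
Take $K'$ and $R'$ from Lemma~\ref{lem:qc} for $\eta/2$, and let $K=\sqrt{K'}$. The action is equicontinuous. So there is a small $t_0>0$ such that $\exp_{gx}^{-1}\circ g\circ\exp_x$ is $K'$-quasiconformal on $B(0,R't_0)$, for all $g$ and $x$. Also, $\exp_{gx}w=gx+w+O_M(|w|^2)$. After decreasing $t_0$, we obtain for every $t\le t_0$ a linear similarity $A_g:T_xM\to\real^n$ with
\[
|g\exp_xv-gx-A_gv|<\eta t\norm{A_g}\qquad\text{for }|v|\le t.
\]
This strict inequality persists when $g$ is perturbed and $A_g$ is kept fixed. So we may take $g\mapsto A_g$ to be Borel with finitely many values. The map $A$ defined by $(Av)(g)=A_gv$ is a similarity with $\norm{A}^2=\int\norm{A_g}^2dg$. Thus (i) can be achieved for every $t\le t_0$.

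It remains to choose $t$. Let $\mu(t)=\max\{|\Phi(y)-o|:d(x,y)\le t\}$, which is continuous and nondecreasing. By (i),
\[
(1-\eta)t\norm{A}\le\mu(t)\le(1+\eta)t\norm{A},
\]
and $|\Phi(y)-o|\ge\frac34\mu(t)$ when $d(x,y)=t$. Choose $R_0$ such that $|\Phi(y)-\Phi(x)|>2R_0$ whenever $d(x,y)\ge t_0$. Given $R\le R_0$, choose $t<t_0$ with $\mu(t)=2R$. Every $y$ with $d(x,y)\ge t$ then has $|\Phi(y)-o|\ge\frac32R$, and (ii) follows. Property (iii) holds because $\Phi^{-1}$ is uniformly continuous.
\end{proof}

So $X$ is $(3\eta,R_0)$-flat, and $Z_r$ is defined. Next, we check that $Z_r$ carries the original smooth structure.

\begin{lemma}
\label{lem:diffeo}
Let $\eta$ be small enough in terms of $m$. For all sufficiently small $r$, there is a diffeomorphism $\psi:Z_r\to M$. As $r\to0$, the distance between $\psi(z)$ and $\Phi^{-1}(o)$ tends to zero uniformly over $z\in Z_r$ and $o\in X$ with $|z-o|\le r$.
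\end{lemma}
\begin{proof}
For $o=\Phi(x)$, let $t_o$ and $A_o$ be given by Lemma~\ref{lem:similar} with $R=1000r$. Take $V=V(o,r)=o+\im A_o$, and define an affine map $b_o:H\to\real^n$ by
\[
b_o(z)=x+A_o^{-1}T_V(z-o).
\]
The norm $\norm{Db_o}$ lies between $t_o/(3000r)$ and $t_o/(1000r)$. By Lemma~\ref{lem:similar}, for small $r$,
\[
|b_o-\Phi^{-1}|\le\eta t_o+O_M(t_o^2)\le2\eta t_o\qquad\text{on }X\cap B(o,1000r).
\]

Let $p\in P\cap B(o,10r)$. The last bound, used at both $o$ and $p$, gives $|b_p-b_o|=O(\eta(t_o+t_p))$ on $V\cap B(o,20r)$. On $V^\perp$, $Db_o$ vanishes and $Db_p$ is $O(\eta t_p/r)$, by Lemma~\ref{lem:planes}(i). Hence $\norm{Db_p-Db_o}=O(\eta(t_o+t_p)/r)$. Comparing norms shows that $t_p=O(t_o)$. Therefore the blend $b(z)=\sum_{p\in P}\omega(z,p)b_p(z)$ satisfies
\[
|b-b_o|=O(\eta t_o),\qquad\norm{Db-Db_o}=O(\eta t_o/r)
\]
on the convex set $W_o\cap B(o,5r)$.

Let $\nu$ be the nearest point map onto $M$, and put $\psi=\nu\circ b$. On the same convex set, $b$ stays within $O(t_o)$ of $x$. For small $r$, $D\nu$ is then within $\eta$ of the projection onto $T_xM$. So $\norm{D\psi-Db_o}=O(\eta t_o/r)$, and $|\psi-x|=O(t_o)$. This proves the last claim of the lemma. Chords of $Z_r\cap B(o,5r)$ make an angle $O(\eta)$ with $V$, and $Db_o$ is a similarity along $V$. Thus $\psi$ is an injective immersion on $Z_r\cap B(o,5r)$.

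Suppose that $\psi(z)=\psi(z')$ for some $z,z'\in Z_r$. Choose $o=\Phi(x)$ and $o'=\Phi(x')$ within $O(\eta r)$ of $z$ and $z'$, and assume that $t_{o'}\le t_o$. Both $x$ and $x'$ are within $O(\eta t_o)$ of $\psi(z)$. Lemma~\ref{lem:similar}(i) then gives $|o-o'|=O(\eta r)$. So $z,z'\in B(o,5r)$, and $z=z'$. Finally, $\psi(Z_r)$ is open and closed in the connected manifold $M$.
\end{proof}

We are now in a position to prove the first main result.

\begin{theorem}
\label{thm:compact}
For every $m\ge2$ there exists $K_m>1$ such that the following holds. Let a compact group $G$ act continuously by $K_m$-quasiconformal homeomorphisms on a closed connected Riemannian $m$-manifold $M$. Then there are homeomorphisms $h:M\to M$, arbitrarily close to the identity, such that $g\mapsto hgh^{-1}$ is a smooth action for the given smooth structure of $M$.
\end{theorem}
\begin{proof}
Fix $\eta$ so small that Lemma~\ref{lem:diffeo} holds and Theorem~\ref{thm:recon} applies to $Z_r$ with $\delta=3\eta$. Take $K_m$ from Lemma~\ref{lem:similar}. Let $f:Z_r\to X$ be the equivariant homeomorphism, and put $h=\psi\circ f^{-1}\circ\Phi$. Then $hgh^{-1}=\psi\circ g|_{Z_r}\circ\psi^{-1}$, which is a smooth action. By Lemma~\ref{lem:diffeo}, $h$ tends to the identity as $r\to0$.
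\end{proof}

\section{Groups with property (T)}
\label{sec:kazhdan}

We now assume small distortion only for generators. Long words may have large distortion, so the argument of Lemma~\ref{lem:similar} is not available. We show instead that on each small ball of $X$, a typical group element is nearly isometric.

For the next three lemmas, a compact group $G$ acts continuously on $M$. We are given $\kappa>0$ and a subset $S\subset G$ whose elements act by $(1+\eps)$-bi-Lipschitz maps, such that
\begin{equation}
\label{eq:gap}
\Bigl\|F-\int F\Bigr\|_2\le\frac1\kappa\sup_{s\in S}\norm{F(s\,\cdot)-F}_2\qquad\text{for all }F\in L^2(G).
\end{equation}
This always holds for $S=G$ and $\kappa=1$. Define
\[
\hat d(x,y)=\Bigl(\int_Gd(gx,gy)^2\,dg\Bigr)^{1/2}.
\]
This is a continuous metric on $M$, so it induces the topology of $M$. We write $\hat B(x,R)$ for its closed balls.

\begin{lemma}
\label{lem:moments}
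Let $q_0\ge4$ be a power of 2, and let $\eps$ be small enough in terms of $\kappa$ and $q_0$. For $x,y\in M$, the function $F(g)=d(gx,gy)$ satisfies
\[
\norm{F-\hat d(x,y)}_2\le\frac{2\eps}{\kappa}\,\hat d(x,y),\qquad\norm{F}_{q_0}\le2\,\hat d(x,y).
\]
\end{lemma}
\begin{proof}
For $s\in S$, we have $|F(sg)-F(g)|\le\eps F(g)$. By \eqref{eq:gap}, the variance of $F$ is at most $(\eps/\kappa)^2\norm{F}_2^2$. The first bound follows from
\[
\bigl\|F-\norm{F}_2\bigr\|_2^2=2\norm{F}_2\bigl(\norm{F}_2-\norm{F}_1\bigr)\le2\bigl(\norm{F}_2^2-\norm{F}_1^2\bigr).
\]
For $1\le q\le q_0$, we have $|F(sg)^q-F(g)^q|\le2q\eps F(g)^q$. So the variance of $F^q$ is at most $\frac12\int F^{2q}$, which means that $\norm{F}_{2q}\le2^{1/(2q)}\norm{F}_q$. Apply this for $q=2,4,\ldots,q_0/2$.
\end{proof}

A chaining argument upgrades this from one pair of points to a whole ball.

\begin{lemma}
\label{lem:typical}
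Let $\eta\in(0,1/4)$. Let $\eps$ be small enough in terms of $m$, $\kappa$ and $\eta$, and let $R$ be small enough in terms of $M$. For every $x\in M$, there exists $g\in G$ such that
\[
|d(gy,gz)-\hat d(y,z)|\le\eta R\qquad\text{for all }y,z\in\hat B(x,R).
\]
\end{lemma}
\begin{proof}
Given $i$ points of $M$ and $\tau>0$, Lemma~\ref{lem:moments} and Chebyshev's inequality show that
\begin{equation}
\label{eq:finite}
|d(gy,gz)-\hat d(y,z)|\le\tau\,\hat d(y,z)\quad\text{for all pairs $y,z$ of these points},
\end{equation}
for all $g$ outside a set of measure at most $(2i\eps/(\kappa\tau))^2$.

There is an integer $\ell$, depending only on $m$, such that for small $t$, a $d$-ball of radius $2t$ contains at most $\ell$ points that are $(t/4)$-separated. Suppose that a $\hat d$-ball of radius $t\le R$ contained $\ell+1$ points that are $(t/2)$-separated for $\hat d$. Applying \eqref{eq:finite} with $\tau=1/2$ to them and to the center would give a contradiction. So every such ball is covered by at most $\ell$ balls of half the radius, centered in it.

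Starting from $\hat B(x,R)$ and repeating this, we obtain a tree of centers. Level $j$ has at most $\ell^j$ points, and each of them is within $2^{-j}R$ of its children. Every $y\in\hat B(x,R)$ is the limit of a branch $(y_j)$ with $\hat d(y,y_j)\le2^{-j}R$.

Choose $q_0$ such that $\ell^{1/q_0}\le\sqrt2$. Let $\Delta_j(g)$ be the maximum of $d(gp,gp')$ over the points $p$ of level $j$ and their children $p'$. By Lemma~\ref{lem:moments},
\[
\norm{\Delta_j}_{q_0}\le\ell^{(j+1)/q_0}\cdot2\cdot2^{-j}R\le4\cdot2^{-j/2}R.
\]
By Markov's inequality, $\sum_{j\ge J}\Delta_j(g)\le28\cdot2^{-J/2}R$ on a set of measure at least $1/2$.

Fix $J$ such that $56\cdot2^{-J/2}+2\cdot2^{-J}\le\eta/2$. For small $\eps$, some $g$ in this set also satisfies \eqref{eq:finite} for the points of level $J$, with $\tau=\eta/8$. These points are at most $4R$ apart. For this $g$ and all $y,z\in\hat B(x,R)$, comparison with $y_J$ and $z_J$ gives
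\[
|d(gy,gz)-\hat d(y,z)|\le\bigl(56\cdot2^{-J/2}+2\cdot2^{-J}\bigr)R+\eta R/2\le\eta R. \qedhere
\]
\end{proof}

We deduce that $X=\Phi(M)$ is flat below a scale that does not depend on the action.

\begin{lemma}
\label{lem:flat}
For every $\delta>0$, there exist $\eps>0$, depending only on $m$, $\kappa$ and $\delta$, and $R_0>0$, depending only on $M\subset\real^n$ and $\delta$, such that $X$ is $(\delta,R_0)$-flat.
\end{lemma}
\begin{proof}
On $M$, the Euclidean distance is at most $d$, at least a constant multiple of $d$, and at least $d-O_M(d^2)$. By the $L^4$ bound in Lemma~\ref{lem:moments}, the same three comparisons hold between $|\Phi(y)-\Phi(z)|$ and $\hat d(y,z)$.

Fix a small $\eta$, let $R$ be small in terms of $M$ and $\eta$, and let $o=\Phi(x)$. Then $X\cap B(o,R)\subset\Phi(\hat B(x,4R))$. Take $g$ from Lemma~\ref{lem:typical} for $\hat B(x,4R)$. On this ball, define $v(y)=\exp_{gx}^{-1}(gy)\in T_{gx}M\cong\real^m$. Then
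\[
|v(y)-v(z)|=|\Phi(y)-\Phi(z)|+O(\eta R).
\]
Since $v(x)=0$, polarization gives
\begin{equation}
\label{eq:polar}
\langle\Phi(y)-o,\Phi(z)-o\rangle=\langle v(y),v(z)\rangle+O(\eta R^2).
\end{equation}

The set $g\hat B(x,4R)$ contains $gx$, and its boundary points are at distance at least $3R$ from $gx$. Geodesic balls are connected, so the image of $v$ contains the open ball of radius $3R$. Choose $y_1,\ldots,y_m$ with $v(y_i)=Re_i$, and define a linear map $A:\real^m\to H$ by $Ae_i=(\Phi(y_i)-o)/R$. By \eqref{eq:polar}, $A^*A=I+O(\eta)$. Expanding the square and using \eqref{eq:polar} again gives
\[
|\Phi(y)-o-Av(y)|^2=O(\eta R^2)\qquad\text{for all }y\in\hat B(x,4R).
\]
Every point of $(o+\im A)\cap B(o,R)$ has the form $o+Av(y)$. Hence $o+\im A$ $O(\sqrt\eta)$-fits $X$ in $B(o,R)$.
\end{proof}

It remains to produce the compact group. Let $\Gamma$ have property~(T), with finite generating set $S$ and constant $\kappa$. The next lemma is due to Fisher and Margulis~\cite{FM}, and we include a short proof.

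\begin{lemma}
\label{lem:contract}
There exist an integer $k$ and $\eps_1>0$, depending only on $\Gamma$ and $S$, such that the following holds. Suppose that $\Gamma$ acts linearly on a Hilbert space and every $s\in S$ has norm at most $1+\eps_1$. Then the operator $Q=\bigl(|S|^{-1}\sum_{s\in S}s\bigr)^k$ satisfies $\disp(Qv)\le\frac12\disp(v)$ for all $v$.
\end{lemma}
\begin{proof}
Consider an orthogonal representation, and a vector $v$ orthogonal to the invariant vectors. Some $s\in S$ has $|sv-v|\ge\kappa|v|$, and $S$ contains the identity. So averaging over $S$ shrinks $v$ by a factor $\lambda<1$ that depends only on $\kappa$ and $|S|$. Thus $\disp(Qv)\le2\lambda^k\disp(v)/\kappa$. Choose $k$ with $2\lambda^k/\kappa\le1/4$. By Lemma~\ref{lem:delorme}, we then have $\disp(Qv)\le\frac14\disp(v)$ for every affine isometric action.

Suppose that the lemma fails for $\eps_1=1/i$ and a vector $v_i$, for every $i$. Normalize so that $\disp(v_i)=1$, and take the ultralimit of the spaces with base points $v_i$. This gives an affine isometric action and a point $v$ with $\disp(v)=1$ and $\disp(Qv)\ge1/2$, a contradiction.
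\end{proof}

We apply this to the distance function on $M\times M$.

\begin{lemma}
\label{lem:average}
Let $\alpha$ and $\beta$ be actions of $\Gamma$ on $M$ in which the elements of $S$ are $(1+\eps)$-bi-Lipschitz, with $\eps$ small enough in terms of $\Gamma$, $S$ and $m$. Let $\Gamma$ act on $L^2(M\times M)$ through $\alpha\times\beta$, and put $d_j=Q^jd$.
\begin{enumerate}
\item[(i)] The functions $d_j$ converge uniformly to an invariant continuous function $d_\infty$, and $\norm{d_\infty-d}_\infty\le C\disp(d)^{1/(m+1)}$. Here $C$ depends only on $M$, $\Gamma$ and $S$.
\item[(ii)] If $\alpha=\beta$, then $d_\infty$ is a metric.
\end{enumerate}
\end{lemma}
\begin{proof}
The generators have norm at most $(1+\eps)^m$ on $L^2(M\times M)$. Let $\sigma=\disp(d)$, which is $O_M(1)$. Lemma~\ref{lem:contract} gives $\disp(d_j)\le2^{-j}\sigma$, and hence $\norm{d_{j+1}-d_j}_2\le C2^{-j}\sigma$.

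Put $a=2^{-1/(4m+4)}$, and require that $(1+\eps)^k\le1/a$. Then $d_j$ is $a^{-j}$-Lipschitz in each variable. Let $F$ be an $L$-Lipschitz function on $M\times M$ with $\norm{F}_\infty=t$. We have $|F|\ge t/2$ on a ball of radius $t/(2L)$, so $t\min(t/L,1)^m=O_M(\norm{F}_2)$. Applying this to $d_{j+1}-d_j$ gives
\[
\norm{d_{j+1}-d_j}_\infty\le C(2^{-j}\sigma)^{1/(m+1)}a^{-j}=C\sigma^{1/(m+1)}a^{3j}.
\]
This proves convergence and the bound in (i). The limit is invariant because $\disp(d_j)\to0$.

Consider (ii). Each $d_j$ is an average of metrics, and $d_j\ge a^jd$. So $d_\infty$ is a pseudometric, and $d_\infty\ge a^jd-Ca^{3j}$ for every $j$. If $d(x,y)>0$, the right hand side is positive at $(x,y)$ for large $j$.
\end{proof}

Combining these results gives the second main theorem.

\begin{theorem}
\label{thm:kazhdan}
Let $\Gamma$ be a group with property~(T), let $S$ be a finite generating set, and let $m\ge2$. There exists $\eps>0$, depending only on $\Gamma$, $S$ and $m$, such that the following holds. Let $\Gamma$ act on a closed connected Riemannian $m$-manifold $M$ so that the elements of $S$ are $(1+\eps)$-bi-Lipschitz. Then $M$ is equivariantly homeomorphic to a smooth closed Riemannian manifold on which $\Gamma$ acts by isometries.
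\end{theorem}
\begin{proof}
By Lemma~\ref{lem:average}(ii), $\Gamma$ preserves a continuous metric $d_\infty$ on $M$. The closure $G$ of its image in $\Isom(M,d_\infty)$ is compact and acts continuously on $M$. As $\Gamma$ has dense image, the only $\Gamma$-invariant functions in $L^2(G)$ are constants. So property~(T) gives \eqref{eq:gap}. By Lemma~\ref{lem:flat}, $X$ is flat enough for Theorem~\ref{thm:recon}. The required manifold is $Z_r$, with the metric induced by $H$.
\end{proof}

\section{Local rigidity}
\label{sec:rigid}

When a nearby isometric action is given, it supplies a model from which the reconstruction can start. We treat two cases together:
\begin{enumerate}
\item[(a)] $\Gamma$ is a compact group, $S=\Gamma$, and all actions are continuous;
\item[(b)] $\Gamma$ has property~(T), and $S$ is a finite generating set.
\end{enumerate}

\begin{theorem}
\label{thm:rigid}
Let $\tau>0$. There exists $\eps>0$, depending only on $M$ and $\tau$ in case (a), and also on $\Gamma$ and $S$ in case (b), such that the following holds. Let $\alpha$ be an isometric action of $\Gamma$ on $M$. Let $\beta$ be an action such that, for all $s\in S$, $\beta(s)$ is $(1+\eps)$-bi-Lipschitz and $\sup_xd(\alpha(s)x,\beta(s)x)\le\eps$. Then there is a homeomorphism $h$ of $M$, moving points by at most $\tau$, such that $\beta(\gamma)=h\alpha(\gamma)h^{-1}$ for all $\gamma\in\Gamma$.
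\end{theorem}
\begin{proof}
In case (a), let $G=\Gamma$. In case (b), Lemma~\ref{lem:average}(ii) gives a $\beta$-invariant metric $d'$, and we let $G$ be the closure of $(\alpha\times\beta)(\Gamma)$ in $\Isom(M,d)\times\Isom(M,d')$. In both cases, $\alpha$ and $\beta$ are continuous actions of the compact group $G$, and \eqref{eq:gap} holds. Let $\Phi_\alpha,\Phi_\beta:M\to H$ be the corresponding embeddings, and put $Y=\Phi_\alpha(M)$ and $X=\Phi_\beta(M)$.

We claim that $\sup_x|\Phi_\alpha(x)-\Phi_\beta(x)|\to0$ as $\eps\to0$, uniformly in the actions. In case (a), this supremum is at most $\eps$. In case (b), apply Lemma~\ref{lem:average}(i) to $\alpha\times\beta$, for which $\disp(d)=O_M(\eps)$. All the functions $d_j$ have the same Haar average over each $G$-orbit in $M\times M$, and $d_\infty$ is $G$-invariant. Hence
\[
\int_Gd(\alpha(g)x,\beta(g)x)\,dg=d_\infty(x,x)\le C\eps^{1/(m+1)}.
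\]
The claim follows because $d$ is bounded.

Since $\alpha(G)$ lies in the compact Lie group $\Isom(M,d)$, the map $\Phi_\alpha$ is a smooth isometric embedding. Its second derivatives are $O_M(1)$, and $d(x,y)=O_M(|\Phi_\alpha(x)-\Phi_\alpha(y)|)$. Fix $\theta>0$, small in terms of $m$. For $r$ small in terms of $M$ and $\theta$, two properties hold at every $y\in Y$. The chords of $Y\cap B(y,6r)$ make angles at most $\theta$ with $T_yY$. The tangent disc of radius $r$ at $y$ lies within $\theta r$ of $Y$.

Take $\delta=\theta$ in Lemma~\ref{lem:flat}, and fix such an $r\le R_0/1000$. Then choose $\eps$ so small that $X$ is $(\theta,R_0)$-flat and $|\Phi_\alpha-\Phi_\beta|\le\theta r$. Given $o\in X$, pick $y\in Y$ within $\theta r$ of $o$. The tangent disc at $y$ lies within $2\theta r$ of $X$, and so within $O(\theta r)$ of $V(o,r)$. Therefore the chords of $Y\cap B(o,5r)$ make angles $O(\theta)$ with $V(o,r)$. This shows that $Y$ is an invariant $(O(\theta),r)$-model of $X$.

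Theorem~\ref{thm:recon} gives an equivariant homeomorphism $f:Y\to X$. The map $h=\Phi_\beta^{-1}\circ f\circ\Phi_\alpha$ conjugates $\alpha$ to $\beta$. Moreover, $|\Phi_\alpha(hx)-\Phi_\alpha(x)|=O(\theta r)$. So $d(hx,x)=O_M(r)$, which is at most $\tau$ if $r$ was chosen small enough.
\end{proof}

Every sufficiently $C^1$-small perturbation of $\alpha$ on $S$ satisfies the hypothesis. We finish by showing that the isometric action need not be given in advance.

\begin{theorem}
\label{thm:isom}
There exists $\eps>0$, depending only on $M$ in case (a), and also on $\Gamma$ and $S$ in case (b), such that the following holds. Every action of $\Gamma$ on $M$ in which the elements of $S$ are $(1+\eps)$-bi-Lipschitz is topologically conjugate to an action by isometries of the given metric on $M$.
\end{theorem}
\begin{proof}
Consider case (b). Suppose that there are counterexamples with $\eps\to0$. By the Arzel\`a--Ascoli theorem, a subsequence converges uniformly on $S$ to an isometric action of $\Gamma$. This contradicts Theorem~\ref{thm:rigid}.

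Consider case (a). Replace $\Gamma$ by its image, which is a compact Lie group by Theorem~\ref{thm:compact}. By the Arzel\`a--Ascoli theorem, each element is uniformly close to an isometry, with an error that tends to zero with $\eps$. We can choose this isometry continuously. Indeed, realize $\Isom(M,d)$ as a matrix group, blend locally constant choices with a partition of unity on $\Gamma$, and take the nearest point of $\Isom(M,d)$. The resulting map is almost a homomorphism. By Lemma~\ref{lem:gkr}, it is close to an isometric action, and Theorem~\ref{thm:rigid} applies.
\end{proof}

\section{Conclusion}

Averaging an implicit reconstruction over a compact group yields invariant smooth models at every scale. As a result, actions of compact groups and of groups with property~(T) are smoothable in all dimensions when their distortion is small. The conjugacy in Theorem~\ref{thm:compact} cannot be bi-Lipschitz in general. To see this, conjugate a reflection of $S^2$ by a map of small dilatation that sends the equator to a curve of Hausdorff dimension greater than one.

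Several questions remain. Our constants are not explicit, so we do not recover Grillet's value $1/4000$ for cyclic groups in dimension three. We do not know whether they can be made independent of $m$. We also do not know whether the smooth manifold in Theorem~\ref{thm:kazhdan} is always diffeomorphic to $M$, although Theorem~\ref{thm:isom} gives this when $\eps$ may depend on $M$. Finally, our method says nothing about whether a wild involution of $S^3$ can be Lipschitz with a large constant.

\end{document}
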